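\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[linktocpage]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\sg}[1]{^{\langle #1\rangle}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Heat smoothing on the Hamming cube]{Heat smoothing and Bernstein-Markov inequalities on the Hamming cube for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider functions on the Hamming cube whose Walsh expansion starts at degree $k$. For every $p\in(2,\infty)$ we prove that the heat semigroup contracts their $L^p$ norm at rate $c_p\,k/\log(2k)$, in every dimension. This is the rate of the heat smoothing conjecture of Mendel and Naor up to one logarithm, whereas the published estimates lose a power of $k$. In the underlying energy inequality, the logarithm multiplies only the energy of the modulus. For polynomials of degree $d$, the same method bounds the Laplacian on $L^p$ by $C_p\,d\log(2d)$ if $p$ is an even integer, and by $C_p\,d^{1+1/p}$ for all $p>2$.
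\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\{-1,1\}^n$ be the Hamming cube with the uniform probability measure. We write $\E$ for the corresponding mean and $\|f\|_p=(\E|f|^p)^{1/p}$. If $x^i$ denotes the point $x$ with its $i$-th coordinate changed, the partial derivatives, the Laplacian, the gradient and the energy of a real function $f$ are
\begin{gather*}
D_if(x):=\frac{f(x)-f(x^i)}{2},\qquad \Delta f:=\sum_{i=1}^nD_if,\\
|\nabla f|^2:=\sum_{i=1}^n|D_if|^2,\qquad \En(f):=\E|\nabla f|^2 .
\end{gather*}
The Walsh functions $\chi_R(x)=\prod_{i\in R}x_i$ satisfy $\Delta\chi_R=|R|\chi_R$. Those with $|R|\geq k$ span the tail space $\T_k$, and those with $|R|\leq d$ span the space $\Pol_d$ of polynomials of degree at most $d$.

This article is about two inequalities which are immediate for $p=2$. The first one is the heat smoothing inequality
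\begin{equation}\label{HS}
\|e^{-t\Delta}f\|_p\leq e^{-c_pkt}\|f\|_p,\qquad f\in\T_k,\ t\geq0,
\end{equation}
and the second one is the Bernstein-Markov inequality
\begin{equation}\label{BM}
\|\Delta f\|_p\leq C_p\,d\,\|f\|_p,\qquad f\in\Pol_d .
\end{equation}
In both cases one asks for constants which do not depend on $n$. Interpolation does not apply directly, because the inequalities are restricted to subspaces.

For $p\geq2$, an argument of Meyer \cite{meyer} gives \eqref{HS} with $\min(t,t^2)$ in place of $t$. Mendel and Naor \cite{MN} proved an estimate with a power of $t$ for functions with values in a $K$-convex space, and used it to construct super-expanders. They asked whether the exponent can be taken linear in $t$. This question is known as the heat smoothing conjecture. Its scalar form \eqref{HS} was studied by Heilman, Mossel and Oleszkiewicz \cite{HMO}, who proved it for $k=1$ and also treated functions with values in $\{-1,0,1\}$. Eskenazis and Ivanisvili \cite{EI} treated functions with narrow spectrum. For general functions, set
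\[
\alpha(p):=1+\frac2\pi\arcsin\Big|1-\frac2p\Big| .
\]
The results of \cite{EI}, completed for $p\in(3/2,3)$ by Ivanisvili and Nazarov \cite{IN}, give for all $p\in(1,\infty)$
\begin{align}
\|\Delta f\|_p&\geq c_p\,k^{2-\alpha(p)}\|f\|_p,& f&\in\T_k,\label{EItail}\\
\|\Delta f\|_p&\leq 10\,d^{\alpha(p)}\|f\|_p,& f&\in\Pol_d.\label{EIpol}
\end{align}
For $p\geq 2$, Meyer's estimate gives \eqref{EItail} with the exponent $1/2$, which is better for large $p$. The conjecture predicts the exponent $1$. These are the best general bounds that we know in the literature.

Our main result removes the loss of a power for every $p>2$.

\begin{theorem}\label{theoHeat}
Let $p\in(2,\infty)$. There exists $c_p>0$ such that for all $n\geq k\geq1$, $f\in\T_k$ and $t\geq0$,
\begin{equation}\label{heat}
\|e^{-t\Delta}f\|_p\leq\exp\Big(-\frac{c_p\,kt}{\log(2k)}\Big)\|f\|_p .
\end{equation}
Moreover,
\begin{equation}\label{reverse}
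\|\Delta f\|_p\geq\frac{c_p\,k}{\log(2k)}\|f\|_p,\qquad
\|\nabla f\|_p\geq c_p\Big(\frac{k}{\log(2k)}\Big)^{1/2}\|f\|_p .
\end{equation}
\end{theorem}

A Walsh function of degree $k$ shows that the powers of $k$ are optimal. Theorem \ref{theoHeat} falls short of \eqref{HS} by the factor $\log(2k)$, which we are not able to remove. The next result, from which Theorem \ref{theoHeat} follows, locates this factor. We use the notation $s\sg{r}=|s|^r\operatorname{sgn}s$.

\begin{theorem}\label{theoEnergy}
Let $p\in(2,\infty)$. There exists $C_p$ such that for all $n\geq k\geq1$ and $f\in\T_k$,
\begin{equation}\label{energy}
k\,\|f\|_p^p\leq C_p\Big(\En\big(f\sg{p/2}\big)+\log(2k)\,\En\big(|f|^{p/2}\big)\Big).
\end{equation}
\end{theorem}

In particular, both inequalities in \eqref{reverse} hold without the logarithm for those $f\in\T_k$ which satisfy $\En(|f|^{p/2})\leq k\|f\|_p^p/(2C_p\log(2k))$, whatever the sign of $f$.

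The same argument, with one sign reversed, applies to polynomials.

\begin{theorem}\label{theoBern}
Let $p\in(2,\infty)$ and let $m$ be an integer with $1\leq m<p$. There exists $C_p$ such that for all $n\geq d\geq1$ and $f\in\Pol_d$,
\begin{equation}\label{bern}
\|\Delta f\|_p\leq C_p\,d^{\alpha(p/m)}\log(2d)\,\|f\|_p .
\end{equation}
In particular $\|\Delta f\|_p\leq C_p\,d\log(2d)\|f\|_p$ if $p$ is an even integer, and $\|\Delta f\|_p\leq C_p\,d^{1+1/p}\|f\|_p$ for every $p>2$.
\end{theorem}

This improves the exponent in \eqref{EIpol} for all $p>3$. As $p\to\infty$ the new exponent tends to $1$, while $\alpha(p)$ tends to $2$.

The proofs use the probability density $|f|^p/\|f\|_p^p$. If it is a product, H\"older's inequality turns the $L^p$ problem into an $L^2$ problem with a product weight, and the latter is solved by orthogonality. In general we draw a point from this density and freeze more and more of its coordinates, chosen at random. On each subcube we build a product weight from the conditional marginals. The marginals are martingales, so the errors made in updating the weights form a telescoping sum, which is bounded by $\En(|f|^{p/2})$. The idea that conditioning on random coordinates brings a measure close to a product, with a telescoping bound, is due to Montanari \cite{Mon} and to Raghavendra and Tan \cite{RT}. The weights are updated by Stein's method of analytic interpolation \cite{stein}.

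Here is the plan of the article. Section 2 relates the $L^p$ estimates to the function $f\sg{p/2}$. In Section 3 we introduce the weighted quadratic forms, and in Section 4 we follow them along random restrictions. Theorems \ref{theoHeat} and \ref{theoEnergy} are proved in Section 5, and Theorem \ref{theoBern} in Section 6.

\textbf{Notations:} From now on $p\in(2,\infty)$ is fixed and $\gamma:=1-2/p$. The letters $c$ and $C$ stand for positive constants which depend only on $p$ and may change from line to line. For $S\subset[n]=\{1,\dots,n\}$ we set $\Omega_S=\{-1,1\}^S$. Means, norms, scalar products and energies of functions on $\Omega_S$ refer to the uniform probability on $\Omega_S$. We keep the symbol $\EE$ for the expectation of the random variables introduced in Section 4.

\section{The signed power of a function and the heat semigroup}

In this section we reduce the $L^p$ estimates to $L^2$ estimates for $f\sg{p/2}$. The first inequality of the next lemma is that of Stroock \cite{stroock} and Varopoulos \cite{varo}.

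\begin{lemma}\label{lemmaSV}
For all real $s,t$ and all $r>1$,
\begin{equation}\label{SVpoint}
\big(s\sg{r/2}-t\sg{r/2}\big)^2\leq\frac{r^2}{4(r-1)}(s-t)\big(s\sg{r-1}-t\sg{r-1}\big).
\end{equation}
Moreover,
\begin{equation}\label{Mazur}
2^{2-p}|s-t|^p\leq\big(s\sg{p/2}-t\sg{p/2}\big)^2\leq\frac{p^2}4\big(|s|^{p-2}+|t|^{p-2}\big)(s-t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $s\sg{r/2}-t\sg{r/2}=\frac r2\int_t^s|y|^{r/2-1}dy$. The Cauchy-Schwarz inequality gives \eqref{SVpoint}. For $r=p$, the integral over an interval of given length is smallest when the interval is centered at $0$, and the integrand is largest at an endpoint. This gives \eqref{Mazur}.
\end{proof}

Since $\E[h\Delta f]=\sum_i\E[D_ih\,D_if]$, it follows from \eqref{SVpoint} that
\begin{equation}\label{SV}
\frac{4(r-1)}{r^2}\,\En\big(f\sg{r/2}\big)\leq\E\big[f\sg{r-1}\Delta f\big]\leq\|f\|_r^{r-1}\|\Delta f\|_r .
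\end{equation}
In the same way, \eqref{Mazur} and H\"older's inequality give
\begin{equation}\label{grad}
\En\big(f\sg{p/2}\big)\leq\frac{p^2}2\,\E\big[|f|^{p-2}|\nabla f|^2\big]\leq\frac{p^2}2\|f\|_p^{p-2}\|\nabla f\|_p^2 .
\end{equation}

\begin{proposition}\label{propDecay}
Suppose that $\En(f\sg{p/2})\geq\Lambda\|f\|_p^p$ for all $f\in\T_k$. Then for all $f\in\T_k$ and $t\geq0$,
\[
\|e^{-t\Delta}f\|_p\leq e^{-c\Lambda t}\|f\|_p,\qquad\|\Delta f\|_p\geq c\Lambda\|f\|_p,\qquad\|\nabla f\|_p\geq c\sqrt\Lambda\,\|f\|_p .
\]
\end{proposition}

\begin{proof}
The function $f_t=e^{-t\Delta}f$ stays in $\T_k$. By \eqref{SV},
\[
\frac{d}{dt}\|f_t\|_p^p=-p\,\E\big[f_t\sg{p-1}\Delta f_t\big]\leq-\frac{4(p-1)}p\Lambda\|f_t\|_p^p,
\]
which gives the first estimate. The other two follow from \eqref{SV} and \eqref{grad}.
\end{proof}

\begin{proposition}\label{propStable}
Let $t>0$. Suppose that for all $f\in\Pol_d$ the function $g=f\sg{p/2}$ satisfies
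\begin{equation}\label{stable}
\big\langle(I-e^{-t\Delta})g,g\big\rangle\leq2^{1-2p}\|g\|_2^2 .
\end{equation}
Then $\|\Delta f\|_p\leq t^{-1}\|f\|_p$ for all $f\in\Pol_d$.
\end{proposition}

\begin{proof}
Let $x$ be uniform and let $y$ be obtained from $x$ by the symmetric Markov kernel of $e^{-t\Delta}$. Jensen's inequality and \eqref{Mazur} give
\begin{align*}
\|f-e^{-t\Delta}f\|_p^p&\leq\E_{x,y}|f(x)-f(y)|^p\leq2^{p-2}\,\E_{x,y}|g(x)-g(y)|^2\\
&=2^{p-1}\big\langle(I-e^{-t\Delta})g,g\big\rangle\leq2^{-p}\|f\|_p^p .
\end{align*}
So $I-e^{-t\Delta}$ has norm at most $1/2$ on the invariant subspace $\Pol_d$ of $L^p$. The identity $t\Delta=\sum_{l\geq1}l^{-1}(I-e^{-t\Delta})^l$ holds on each Walsh function. Hence the norm of $t\Delta$ on $\Pol_d$ is at most $\log2$.
\end{proof}

\section{Quadratic forms for product weights}

We fix a sign $\sigma\in\{-1,1\}$. The choice $\sigma=-1$ will serve for tail spaces and the choice $\sigma=1$ for polynomials. For $\beta\in(-1,1)$ we define three functions of $x\in\{-1,1\}$ by
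\[
\rho_\beta(x):=1+\beta x,\qquad w_\beta:=\rho_\beta^{\gamma},\qquad e_\beta:=\frac{w_\beta^{\sigma/2}}{\|w_\beta^{\sigma/2}\|_2}.
\]
If $e$ is a unit vector of the complex space $L^2(\{-1,1\})$, we denote by $\Pi(e)$ the orthogonal projection onto $e^\perp$. Recall that $\|\Pi(e)-\Pi(e')\|^2=1-|\langle e,e'\rangle|^2$.

All the errors will be measured with one convex function. Let $\kappa:=\gamma/2\in(0,1/2)$ and
\[
\Phi(\beta):=1-(1-\beta^2)^\kappa,\qquad B(\beta',\beta):=\Phi(\beta')-\Phi(\beta)-\Phi'(\beta)(\beta'-\beta).
\]
We have $0\leq\Phi(\beta)\leq\beta^2$ and
\begin{equation}\label{Phi2}
\Phi''(\beta)=2\kappa(1-\beta^2)^{\kappa-2}\big(1+(1-2\kappa)\beta^2\big)\geq2\kappa(1-\beta^2)^{\kappa-2}.
\end{equation}
The first two lemmas are inequalities on the two-point space.

\begin{lemma}\label{lemmaTwo}
For all $\beta,\beta'\in(-1,1)$ and $\tau\in\mathbb R$,
\begin{align}
\E\big[\rho_{\beta'}^{3/2}\rho_\beta^{-1/2}\big]&\leq1+CB(\beta',\beta),\label{renyi}\\
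\E\big[\rho_{\beta'}\log(\rho_{\beta'}/\rho_\beta)\big]&\leq CB(\beta',\beta),\label{KL}\\
\big\|\Pi(e_\beta)-\Pi\big((w_{\beta'}/w_\beta)^{-\mathrm i\tau/2}e_{\beta'}\big)\big\|^2&\leq C(1+\tau^2)B(\beta',\beta).\label{angle}
\end{align}
\end{lemma}

\begin{proof}
Put $s=1-|\beta|$, $h=|\beta'-\beta|$ and $r=h/s$. By Taylor's formula, $B(\beta',\beta)=\int_0^h(h-t)\Phi''(\beta\pm t)\,dt$. For $t\leq\min(h/2,s)$ we have $1-(\beta\pm t)^2\leq4s$, so \eqref{Phi2} yields
\begin{equation}\label{Blow}
B(\beta',\beta)\geq c\,s^\kappa\min(r,r^2).
\end{equation}

Let $y=\rho_{\beta'}/\rho_\beta-1$. Then $y>-1$, $|y|=h/\rho_\beta$ and $\E[\rho_\beta y]=0$. We use $(1+y)^{3/2}\leq1+\frac32y+C\min(y^2,|y|^{3/2})$ and $\rho_\beta\geq s$ to get
\[
\E\big[\rho_\beta(1+y)^{3/2}\big]\leq1+Cs\min(r^2,r^{3/2}).
\]
Now $sr^2\leq s^\kappa r^2$, and $sr^{3/2}\leq\sqrt{2s}\,r\leq\sqrt2s^\kappa r$ because $r\leq2/s$. Thus \eqref{renyi} follows from \eqref{Blow}. By Jensen's inequality, the left side of \eqref{KL} is at most twice the logarithm of the left side of \eqref{renyi}. This proves \eqref{KL}.

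For \eqref{angle}, write $\beta=\tanh\theta$, $\beta'=\tanh\theta'$ and $\ell=|\theta'-\theta|$. The two unit vectors are proportional to $e^{ax}$ and $e^{bx}$, where $2a=\sigma\gamma\theta$ and $2b=\sigma\gamma\theta'-\mathrm i\tau\gamma(\theta'-\theta)$. Therefore the left side of \eqref{angle} equals
\[
\frac{|\sinh(a-b)|^2}{\cosh(\gamma\theta)\cosh(\gamma\theta')}
=\frac{\sinh^2(\gamma\ell/2)+\sin^2(\tau\gamma\ell/2)}{\cosh(\gamma\theta)\cosh(\gamma\theta')}\leq(1+\tau^2)V,
\]
where $V\leq1$ is its value at $\tau=0$. It remains to check that $V\leq Cs^\kappa\min(r,r^2)$. Note that $e^{-2|\theta|}\leq s$ and $e^{-2|\theta'|}\leq s(1+r)$.

If $r\leq1/2$, then $1-t^2\geq s/2$ for $t$ between $\beta$ and $\beta'$. Hence $\ell\leq2r\leq1$ and $V\leq Cr^2e^{-\gamma|\theta|}\leq Cs^\kappa r^2$. If $r>1/2$ and $\beta\beta'\leq0$, then $s^\kappa r\geq h\geq\max(s/2,1-s)\geq1/3$, and we use $V\leq1$. If $r>1/2$ and $\beta\beta'>0$, then
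\[
V\leq e^{\gamma(\ell-|\theta|-|\theta'|)}=e^{-2\gamma\min(|\theta|,|\theta'|)}\leq e^{-2\kappa\min(|\theta|,|\theta'|)}\leq\big(s(1+r)\big)^\kappa\leq3s^\kappa r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemmaMatrix}
Let $e,e'$ be unit vectors and $\omega=\|\Pi(e)-\Pi(e')\|$. For $|\lambda|\leq1/4$ we have, in the sense of quadratic forms,
\[
I+(\lambda-\lambda^2)\Pi(e')\leq(1+2\omega^2)\big(I+\lambda\Pi(e)\big).
\]
\end{lemma}

\begin{proof}
Let $\|v\|_2=1$, $t=\|\Pi(e)v\|_2$ and $t'=\|\Pi(e')v\|_2$. Since $|t-t'|\leq\omega$,
\[
(\lambda-\lambda^2)t'^2-\lambda t^2\leq-\lambda^2t'^2+|\lambda|\omega(2t'+\omega)\leq\omega^2+|\lambda|\omega^2\leq\tfrac54\omega^2 .
\]
We conclude with $1+\lambda t^2\geq3/4$.
\end{proof}

We now pass to products. For $S\subset[n]$ and $\beta\in(-1,1)^S$, let $\rho_\beta(x)=\prod_{i\in S}\rho_{\beta_i}(x_i)$ and $w_\beta=\rho_\beta^\gamma$. When these functions are evaluated on a smaller cube, the product is taken over the coordinates of that cube. Let $\Pi_i$ be the projection $\Pi(e_{\beta_i})$ acting on the $i$-th coordinate. For $\lambda>-1$ and $u:\Omega_S\to\mathbb R$ we set
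\begin{gather*}
N_\beta:=\sum_{i\in S}\Pi_i,\qquad A_{\beta,\lambda}:=\prod_{i\in S}(I+\lambda\Pi_i)=(1+\lambda)^{N_\beta},\\
Q_S(u;\beta,\lambda):=\big\langle A_{\beta,\lambda}(w_\beta^{1/2}u),w_\beta^{1/2}u\big\rangle .
\end{gather*}
The form $Q_S$ is positive definite. Since $\E\rho_\beta=1$ and $\gamma+2/p=1$, H\"older's inequality gives
\begin{equation}\label{holder}
\|w_\beta^{1/2}u\|_2\leq\|u\|_p .
\end{equation}
We need three properties of $Q_S$. First, it detects the degree for every choice of $\beta$.

\begin{lemma}\label{lemmaTop}
Let $\beta\in(-1,1)^n$. If $\sigma=-1$, $\lambda\in(-1,0]$ and $f\in\T_k$, then $Q_{[n]}(f;\beta,\lambda)\leq(1+\lambda)^k\|f\|_p^2$. If $\sigma=1$, $\lambda\geq0$ and $f\in\Pol_d$, then $Q_{[n]}(f;\beta,\lambda)\leq(1+\lambda)^d\|f\|_p^2$.
\end{lemma}

\begin{proof}
If $\sigma=-1$, the function $x\mapsto xw_{\beta_i}^{1/2}(x)$ is orthogonal to $e_{\beta_i}$. So $\Pi_i$ fixes $w_\beta^{1/2}\chi_R$ for all $i\in R$. It follows that, for $f\in\T_k$, the function $w_\beta^{1/2}f$ lies in the spectral subspace $\{N_\beta\geq k\}$. If $\sigma=1$, then $\Pi_i$ annihilates $w_\beta^{1/2}\chi_R$ for all $i\notin R$, and for $f\in\Pol_d$ the function $w_\beta^{1/2}f$ lies in $\{N_\beta\leq d\}$. In both cases we conclude by \eqref{holder}.
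\end{proof}

Second, it satisfies an exact identity under random restriction. By a random third of $S$ we mean a subset which contains each element of $S$ independently with probability $1/3$.

\begin{lemma}\label{lemmaRestr}
Let $S'$ be a random third of $S$ and $T=S\setminus S'$. For $\lambda>-1/3$,
\[
Q_S(u;\beta,\lambda)=\E_{S'}\,\E_{y\in\Omega_T}\big[w_\beta(y)\,Q_{S'}(u(y,\cdot);\beta,3\lambda)\big].
\]
\end{lemma}

\begin{proof}
Write $I+\lambda\Pi_i=\frac23I+\frac13(I+3\lambda\Pi_i)$ and expand the product over $i\in S$.
\end{proof}

Third, we may change the weight while dividing $\lambda$ by about $3$.

\begin{proposition}\label{propChange}
Let $|\lambda|\leq1/4$ and define $\tilde\lambda$ by $1+\tilde\lambda=(1+\lambda-\lambda^2)^{1/3}$. Let $\beta,\beta'\in(-1,1)^S$ and $b=\sum_{i\in S}B(\beta_i',\beta_i)$. Then
\[
Q_S(u;\beta',\tilde\lambda)\leq e^{Cb}\,Q_S(u;\beta,\lambda)^{1/3}\,\|u\|_p^{4/3}.
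\]
\end{proposition}

\begin{proof}
Put $w=w_\beta$, $w'=w_{\beta'}$ and $A=A_{\beta',\lambda-\lambda^2}$. The function
\[
F(z):=A^{\frac12-\frac z3}\Big((w'/w)^{z/2}\,w^{1/2}u\Big)
\]
is entire with values in $L^2(\Omega_S)$ and is bounded on the strip $0\leq\operatorname{Re}z\leq3/2$. Since $A^{1/3}=A_{\beta',\tilde\lambda}$, we have $\|F(1)\|_2^2=Q_S(u;\beta',\tilde\lambda)$.

Let $\tau\in\mathbb R$ and let $U$ be the unitary operator of multiplication by $(w'/w)^{\mathrm i\tau/2}$. Then
\[
U^*AU=\bigotimes_{i\in S}\Big(I+(\lambda-\lambda^2)\,\Pi\big((w_{\beta_i'}/w_{\beta_i})^{-\mathrm i\tau/2}e_{\beta_i'}\big)\Big).
\]
Each factor is positive, so Lemma \ref{lemmaMatrix} and \eqref{angle} give $U^*AU\leq e^{C_1(1+\tau^2)b}A_{\beta,\lambda}$ for some $C_1=C_1(p)$. Imaginary powers of $A$ are unitary. Hence
\[
\|F(\mathrm i\tau)\|_2^2\leq e^{C_1(1+\tau^2)b}\,Q_S(u;\beta,\lambda).
\]
On the other side of the strip, H\"older's inequality and \eqref{renyi} give
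\[
\|F(\tfrac32+\mathrm i\tau)\|_2^2=\E\big[w'^{3/2}w^{-1/2}u^2\big]\leq\|u\|_p^2\prod_{i\in S}\Big(\E\big[\rho_{\beta_i'}^{3/2}\rho_{\beta_i}^{-1/2}\big]\Big)^\gamma\leq e^{Cb}\|u\|_p^2 .
\]
The proposition follows from the three lines theorem applied to $e^{C_1b(z^2-1)/2}F(z)$ at $z=1$.
\end{proof}

Finally we describe these objects when the modulus of $u$ is almost constant.

\begin{lemma}\label{lemmaFlat}
Let $u:\Omega_S\to\mathbb R\setminus\{0\}$ with $\|u\|_p=1$, and suppose that $\En(|u|^{p/2})\leq\eta\leq1$. Let $\beta_i=\E[x_i|u|^p]$. Then
\begin{equation}\label{close}
\big\|w_\beta^{1/2}u-u\sg{p/2}\big\|_2^2\leq18\eta,
\end{equation}
and for every $v$ with $\|v\|_2\leq1$,
\begin{equation}\label{compare}
\big|\langle N_\beta v,v\rangle^{1/2}-\En(v)^{1/2}\big|\leq C\sqrt\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let $G=|u|^{p/2}$. The Poincar\'e inequality gives $1-(\E G)^2\leq\eta$, and so $\|G-1\|_2^2=2-2\E G\leq2\eta$. The functions $G-D_iG$ and $(D_iG)^2$ do not depend on $x_i$. Thus $\beta_i=2\E[x_i(G-D_iG)D_iG]$, which gives $|\beta_i|\leq2\|D_iG\|_2$ and $\sum_i\beta_i^2\leq4\eta$. As $\E\rho_{\beta_i}^{1/2}\geq(1-\beta_i^2)^{1/4}\geq1-\beta_i^2$, we obtain
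\[
\|\rho_\beta^{1/2}-1\|_2^2=2-2\prod_i\E\rho_{\beta_i}^{1/2}\leq8\eta .
\]
The two functions in \eqref{close} have the same sign, and $w_\beta^{1/2}|u|=(\rho_\beta^{1/2})^\gamma G^{1-\gamma}$ lies between $\rho_\beta^{1/2}$ and $G$. Their distance in $L^2$ is therefore at most $\|\rho_\beta^{1/2}-G\|_2\leq3\sqrt{2\eta}$.

The operator $D_i$ is the projection $\Pi(e_0)$ acting on the $i$-th coordinate. By \eqref{angle} with $\tau=0$, we have $\|\Pi_i-D_i\|^2\leq CB(\beta_i,0)\leq C\beta_i^2$. The triangle inequality for the vectors $(\Pi_iv)_i$ and $(D_iv)_i$ gives \eqref{compare}.
\end{proof}

\section{Quadratic forms along random restrictions}

In this section $f:\{-1,1\}^n\to\mathbb R$ is any function without zeros such that $\|f\|_p=1$. Let $X$ be a random point of the cube whose law has density $|f|^p$. Independently of $X$, let $S_0=[n]$ and let $S_{j+1}$ be a random third of $S_j$. We denote by $f_j:\Omega_{S_j}\to\mathbb R$ the restriction of $f$ obtained by setting $x_l=X_l$ for all $l\notin S_j$, and we put
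\[
u_j:=\frac{f_j}{\|f_j\|_p},\qquad\beta_i^j:=\E\big[x_i|u_j|^p\big]\quad(i\in S_j).
\]
Thus $\beta_i^j\in(-1,1)$ is the conditional mean of $X_i$ given the frozen coordinates.

Given $S_j$, the density of the frozen coordinates is $\|f_j\|_p^p$. Each index belongs to $S_j$ independently with probability $3^{-j}$. Consequently,
\begin{equation}\label{avEnergy}
\EE\,\En\big(u_j\sg{p/2}\big)=3^{-j}\En\big(f\sg{p/2}\big),\qquad\EE\,\En\big(|u_j|^{p/2}\big)=3^{-j}\En\big(|f|^{p/2}\big).
\end{equation}
If $1-e^{-t}=3^{-j}(1-e^{-s})$, then $\EE\,e^{-s|R\cap S_j|}=e^{-t|R|}$ for every $R\subset[n]$, and so
\begin{equation}\label{avHeat}
\EE\big\langle e^{-s\Delta}u_j\sg{p/2},u_j\sg{p/2}\big\rangle=\big\langle e^{-t\Delta}f\sg{p/2},f\sg{p/2}\big\rangle .
\end{equation}

Let $L\geq1$ be an integer. We define
\[
\lambda_0:=\frac{\sigma}{48L},\qquad\lambda_{j+1}:=(1+3\lambda_j-9\lambda_j^2)^{1/3}-1 .
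\]
Taylor's formula shows that $|\lambda_{j+1}-\lambda_j|\leq6\lambda_j^2$ whenever $|\lambda_j|\leq1/12$. By induction, $|\lambda_j-\lambda_0|\leq24j\lambda_0^2\leq|\lambda_0|/2$ for $j\leq L$. In particular
\begin{equation}\label{lambda}
\frac1{96L}\leq\sigma\lambda_j\leq\frac1{24L},\qquad0\leq j\leq L .
\end{equation}
Set
\[
q_j:=\log Q_{S_j}(u_j;\beta^j,\lambda_j).
\]
The number $q_0$ is not random. The following estimate is the main step of the article.

\begin{proposition}\label{propMain}
For all $0\leq J\leq L$,
\[
\EE\big(q_J-3^{-J}q_0\big)^+\leq C\Big(1+3^{-J}\En\big(|f|^{p/2}\big)\Big).
\]
\end{proposition}

\begin{proof}
Fix $j<J$ and let $T=S_j\setminus S_{j+1}$. Conditionally on the sets and on $(X_l)_{l\notin S_j}$, the vector $X_T=(X_l)_{l\in T}$ has the density $\mu_j(y)=\|u_j(y,\cdot)\|_p^p$ on $\Omega_T$. Define
\begin{align*}
\xi_j&:=\log\frac{w_{\beta^j}(X_T)\,Q_{S_{j+1}}(u_j(X_T,\cdot);\beta^j,3\lambda_j)}{\mu_j(X_T)\,Q_{S_j}(u_j;\beta^j,\lambda_j)},\\
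\zeta_j&:=\log\frac{\mu_j(X_T)}{\rho_{\beta^j}(X_T)},\qquad
b_j:=\sum_{i\in S_{j+1}}B(\beta_i^{j+1},\beta_i^j).
\end{align*}
Lemma \ref{lemmaRestr} says that $\EE\,e^{\xi_j}=1$. Since $\rho_{\beta^j}$ is a probability density on $\Omega_T$, we also have $\EE\,e^{-\zeta_j}=1$. Therefore
\begin{equation}\label{plus}
\EE\,\xi_j^+\leq1,\qquad\EE\,\zeta_j^+\leq1+\EE\,\zeta_j .
\end{equation}
We have $u_j(X_T,\cdot)=\mu_j(X_T)^{1/p}u_{j+1}$, $w_{\beta^j}=\rho_{\beta^j}^\gamma$ and $1-2/p=\gamma$. So the definitions above give the identity
\[
\log Q_{S_{j+1}}(u_{j+1};\beta^j,3\lambda_j)=q_j+\xi_j+\gamma\zeta_j .
\]
By \eqref{lambda} we may apply Proposition \ref{propChange} with $\lambda=3\lambda_j$, for which $\tilde\lambda=\lambda_{j+1}$. We obtain
\[
q_{j+1}\leq\tfrac13(q_j+\xi_j+\gamma\zeta_j)+Cb_j .
\]
Iteration yields
\[
q_J-3^{-J}q_0\leq\sum_{j<J}3^{j-J}\big(\xi_j^++\zeta_j^++Cb_j\big).
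\]
The right side is non-negative. By \eqref{plus}, its expectation is at most
\[
1+3^{-J}\sum_{j<J}3^j\big(\EE\,\zeta_j+C\,\EE\,b_j\big),
\]
and Lemma \ref{lemmaTelescope} below finishes the proof.
\end{proof}

\begin{lemma}\label{lemmaTelescope}
With the notation of the previous proof, both $\sum_{j<J}3^j\,\EE\,b_j$ and $\sum_{j<J}3^j\,\EE\,\zeta_j$ are at most $C\,\En(|f|^{p/2})$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ denote the whole sequence $(S_j)_j$. For every $i\in[n]$ set
\[
M_i^j:=\EE\big[X_i\,\big|\,\mathcal S,\ (X_l)_{l\notin S_j\cup\{i\}}\big],\qquad\delta_j:=\sum_{i=1}^n\EE\,B(M_i^{j+1},M_i^j).
\]
The sequence $(M_i^j)_j$ is a martingale with values in $(-1,1)$, and $M_i^j=\beta_i^j$ when $i\in S_j$. It is a function of $X$ and of the sets $S_j\setminus\{i\}$. Hence it is independent of the family of events $\{i\in S_j\}$, $j\geq0$.

By the martingale property, $\EE\,B(M_i^{j+1},M_i^j)=\EE\,\Phi(M_i^{j+1})-\EE\,\Phi(M_i^j)$. Summing over $j$, and using $0\leq\Phi(\beta)\leq\beta^2$ and Jensen's inequality, we get
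\[
\sum_{j<J}\delta_j\leq\sum_{i=1}^n\EE\,(M_i^J)^2\leq\sum_{i=1}^n\EE\Big(\EE\big[X_i\,\big|\,(X_l)_{l\neq i}\big]^2\Big).
\]
Let $G_\pm$ be the values of $|f|^{p/2}$ at $x_i=\pm1$. The $i$-th term of the last sum is
\[
\E\,\frac{(G_+^2-G_-^2)^2}{2(G_+^2+G_-^2)}\leq\E(G_+-G_-)^2=4\big\|D_i|f|^{p/2}\big\|_2^2 .
\]
Therefore
\begin{equation}\label{telescope}
\sum_{j<J}\delta_j\leq4\,\En\big(|f|^{p/2}\big).
\end{equation}
The independence noted above gives $\EE\,b_j=3^{-j-1}\delta_j$, which proves the first bound.

For $i\in T=S_j\setminus S_{j+1}$, let $\hat\beta_i$ be the conditional mean of $X_i$ given $\mathcal S$, the coordinates outside $S_j$, and the coordinates $l\in T$ with $l<i$. The chain rule reads $\mu_j(X_T)=\prod_{i\in T}\rho_{\hat\beta_i}(X_i)$. By \eqref{KL},
\[
\EE\,\zeta_j=\EE\sum_{i\in T}\E\big[\rho_{\hat\beta_i}\log(\rho_{\hat\beta_i}/\rho_{M_i^j})\big]\leq C\,\EE\sum_{i\in T}B(\hat\beta_i,M_i^j).
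\]
Fix $\mathcal S$ and $i\in T$. The $\sigma$-field defining $\hat\beta_i$ lies between those defining $M_i^j$ and $M_i^{j+1}$. As $B$ is convex in its first variable, Jensen's inequality allows us to replace $\hat\beta_i$ by $M_i^{j+1}$. Using independence once more, we obtain $\EE\,\zeta_j\leq C3^{-j}\delta_j$. We conclude by \eqref{telescope}.
\end{proof}

\section{Heat smoothing on tail spaces for $p>2$}

In this section $\sigma=-1$. We compare the upper bound for $q_0$ given by Lemma \ref{lemmaTop} with a lower bound for $q_J$, at a level $J$ where the restrictions have small energy.

\medskip
\textbf{Proof of Theorem \ref{theoEnergy}.} Both sides of \eqref{energy} are continuous in $f$. After adding a small multiple of $\chi_{[n]}$ and normalizing, we may assume that $f$ has no zeros and $\|f\|_p=1$. Put
\[
g=f\sg{p/2},\qquad\nu=\En(g),\qquad a=\En(|g|)\leq\nu .
\]
If $\nu\geq k$ there is nothing to prove, so we assume $\nu<k$.

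We first check that $\nu\geq1/8$. We may suppose that $\nu\leq1$ and, changing $f$ into $-f$, that $\E g\geq0$. The Poincar\'e inequality then gives $\|g-1\|_2^2\leq2\nu$. Since $|f-1|\leq2|g-1|$ pointwise and $\E f=0$, we get $1\leq2\sqrt{2\nu}$, as claimed.

Let $\eta\in(0,1)$ be a small constant depending only on $p$, to be chosen below. Set
\[
L:=\big\lceil\log_3(8k/\eta)\big\rceil,\qquad K:=\frac\nu L+a,
\]
and let $J\geq0$ be the smallest integer such that $3^{-J}K\leq\eta/4$. Since $K\leq2k$, we have $J\leq L$. Moreover $3^J\leq1+12K/\eta$.

We run the construction of Section 4 and write $h=u_J\sg{p/2}$, $\beta=\beta^J$ and $A=A_{\beta,\lambda_J}$. By \eqref{avEnergy} and Markov's inequality, the event
\begin{equation}\label{good}
\frac{\En(h)}L+\En(|h|)\leq\eta
\end{equation}
has probability at least $3/4$. On this event Lemma \ref{lemmaFlat} applies to $u_J$. If $\eta$ is small enough, \eqref{compare} gives
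\[
\langle N_\beta h,h\rangle\leq2\eta L+C\eta\leq L .
\]
The operator $N_\beta$ has non-negative integer eigenvalues and $-1<\lambda_J<0$, so that $I+\lambda_JN_\beta\leq A\leq I$. By \eqref{lambda}, $\|A^{1/2}h\|_2^2\geq23/24$. Together with \eqref{close} this gives, again for small $\eta$,
\[
e^{q_J/2}=\big\|A^{1/2}(w_\beta^{1/2}u_J)\big\|_2\geq\sqrt{23/24}-\sqrt{18\eta}\geq\frac12 .
\]
We now fix $\eta$. We have shown that $q_J\geq-\log4$ on the event \eqref{good}.

On the other hand, Lemma \ref{lemmaTop} gives $q_0\leq k\log(1+\lambda_0)\leq-k/(48L)$. Since $3^{-J}a\leq1$, Proposition \ref{propMain} implies
\[
\frac34\Big(\frac{3^{-J}k}{48L}-\log4\Big)\leq\EE\big(q_J-3^{-J}q_0\big)^+\leq C .
\]
Hence
\[
k\leq CL\,3^J\leq C(L+\nu+La).
\]
Recall that $L\leq C\log(2k)$. If $k$ exceeds a constant depending on $p$, the term $CL$ is at most $k/2$ and \eqref{energy} follows. For the remaining values of $k$, \eqref{energy} follows from $\nu\geq1/8$. \qed

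\medskip
\textbf{Proof of Theorem \ref{theoHeat}.} Since $\En(|f|^{p/2})\leq\En(f\sg{p/2})$, Theorem \ref{theoEnergy} shows that the assumption of Proposition \ref{propDecay} holds with $\Lambda=ck/\log(2k)$. This gives \eqref{heat} and \eqref{reverse}. \qed

\section{Bernstein-Markov inequalities for $p>2$}

In this section $\sigma=1$. We first show that, up to a logarithm, it is enough to control the modulus of a polynomial.

\begin{proposition}\label{propModulus}
Let $K\geq d\geq1$ and suppose that $\En(|f|^{p/2})\leq K\|f\|_p^p$ for all $f\in\Pol_d$. Then $\|\Delta f\|_p\leq CK\log(2K)\|f\|_p$ for all $f\in\Pol_d$.
\end{proposition}

\begin{proof}
We verify \eqref{stable} for some $t\geq c/(K\log(2K))$ which does not depend on $f$. Let $\eta=2^{1-2p}/40$, let $J$ be the smallest integer such that $3^{-J}K\leq\eta^2$, and take $L=J$. Then $1\leq L\leq C\log(2K)$ and $3^J\leq CK$.

By continuity, we may add a small constant to $f\in\Pol_d$ and assume that $f$ has no zeros and $\|f\|_p=1$. Lemma \ref{lemmaTop} gives $q_0\leq d\leq K$, so Proposition \ref{propMain} yields $\EE\,q_J^+\leq C_2$ for some $C_2=C_2(p)$. By this bound, \eqref{avEnergy} and Markov's inequality, the event
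\[
q_J\leq C_2/\eta\quad\text{and}\quad\En\big(|u_J|^{p/2}\big)\leq\eta
\]
has probability at least $1-2\eta$. We work on this event and write $\beta=\beta^J$, $h=u_J\sg{p/2}$ and $v=w_\beta^{1/2}u_J$. Since $\lambda_JN_\beta\leq A_{\beta,\lambda_J}$, we get from \eqref{lambda} that
\[
\langle N_\beta v,v\rangle\leq96L\,e^{C_2/\eta}.
\]
By \eqref{holder} and \eqref{compare}, $\En(v)\leq C_3L$ for some $C_3=C_3(p)\geq1$. Let $s=\eta/(C_3L)$. Using \eqref{close}, we obtain
\[
\big\langle(I-e^{-s\Delta})h,h\big\rangle\leq2\|h-v\|_2^2+2s\,\En(v)\leq38\eta .
\]
Outside the event, the left side is at most $1$. Define $t$ by $1-e^{-t}=3^{-J}(1-e^{-s})$. Then \eqref{avHeat} gives, for $g=f\sg{p/2}$,
\[
\big\langle(I-e^{-t\Delta})g,g\big\rangle\leq40\eta=2^{1-2p}.
\]
Finally $t\geq3^{-J}s/2\geq c/(K\log(2K))$, and we apply Proposition \ref{propStable}.
\end{proof}

The modulus is handled by the classical device of raising a polynomial to an integer power.

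\medskip
\textbf{Proof of Theorem \ref{theoBern}.} Let $r=p/m>1$ and $f\in\Pol_d$. The function $F=f^m$ has degree at most $md$, and $|f|^{p/2}=|F|^{r/2}$. By \eqref{SV} and by \eqref{EIpol} with the exponent $r$,
\[
\En\big(|f|^{p/2}\big)\leq\En\big(F\sg{r/2}\big)\leq\frac{r^2}{4(r-1)}\|F\|_r^{r-1}\|\Delta F\|_r\leq Cd^{\alpha(r)}\|f\|_p^p .
\]
Proposition \ref{propModulus} with $K=Cd^{\alpha(r)}$ gives \eqref{bern}.

If $p$ is even we take $m=p/2$. Then $r=2$ and $\alpha(r)=1$, and \eqref{EIpol} is only used in $L^2$. In general we take for $m$ an integer nearest to $p/2$. Then $|1-2m/p|\leq1/p$, so $\alpha(p/m)\leq1+\frac2\pi\arcsin\frac1p<1+\frac1p$, and the strict inequality absorbs the logarithm. \qed

\medskip
\textbf{Remarks.} The space $\T_k$ is the annihilator of $\Pol_{k-1}$. By duality, \eqref{reverse} therefore gives a Jackson inequality: for $q\in(1,2)$ and every function $h$ on the cube,
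\[
\inf_{P\in\Pol_{k-1}}\|h-P\|_q\leq C_q\frac{\log(2k)}k\|\Delta h\|_q .
\]

Lust-Piquard \cite{LP} proved that $\|\nabla f\|_p\leq C_p\|\Delta^{1/2}f\|_p$ for $p\geq2$. With the moment inequality $\|\Delta^{1/2}f\|_p^2\leq C\|f\|_p\|\Delta f\|_p$, Theorem \ref{theoBern} gives $\|\nabla f\|_p\leq C_p\sqrt{d\log(2d)}\,\|f\|_p$ on $\Pol_d$ for every even $p$.

The logarithm in our results is the number $L$ of scales. It enters only through \eqref{lambda}: each step moves $\lambda_j$ by about $\lambda_j^2$, so $|\lambda_0|$ has to be of order $1/L$. We do not know whether \eqref{HS} and \eqref{BM} hold as stated for all $p>2$. The method says nothing about them for $p<2$, where \eqref{holder} is not available.

\end{document}
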